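\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,fullpage,times}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}
\DontPrintSemicolon
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\opt}{opt}

\title{Cycles are Unavoidable but Can Be Few:\\ Cycle Factors of Regular Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every $d$-regular digraph on $n$ vertices has a \emph{cycle factor}, that is, a partition of its vertices into directed cycles.
Disjoint cliques show that $n/d$ cycles may be needed.
Christoph, Dragani\'c, Gir\~ao, Hurley, Michel, and M\"uyesser [FOCS~'25] proved that $O((n\log d)/d)$ cycles suffice, and the right order of magnitude remained open, even for undirected graphs.

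We show that $O(n/d)$ cycles always suffice and that such a cycle factor can be found in deterministic polynomial time.
The result holds for the support of every doubly stochastic matrix with entries at most $1/d$.
Moreover, every such matrix is a convex combination of cycle factors with $O(n/d)$ cycles on average.
As a consequence, a tour of length $(1+O(1/d))n$ in a connected $d$-regular graph can be computed in polynomial time; previously, such tours were only known to exist.
Our proof loosely resembles the greedy-and-exchange method of Boehmer, Bredereck, and Nichterlein for cycle-free review assignments.
\end{abstract}

\section{Introduction}

As shown by Christoph et al.~\cite{CDG1}, a uniformly random cycle factor of a $d$-regular digraph on $n$ vertices has $O((n\log d)/d)$ cycles in expectation.
Cycle factors with few cycles are a natural substitute for Hamilton cycles in graphs that need not be connected or expanding, and they are a standard starting point for building short tours~\cite{Vis}.
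They also appear in peer reviewing.
Suppose that each of $n$ agents writes one paper and reviews one paper, and draw an arc from $u$ to $v$ if $u$ is qualified to review the paper of $v$.
Then review assignments are cycle factors, and their cycles are the \emph{review cycles} that Boehmer, Bredereck, and Nichterlein~\cite{BBN} study as opportunities for collusion.

For a random cycle factor the logarithm cannot be removed, since a random permutation of $d$ elements has about $\log d$ cycles.
For the best cycle factor, however, the obvious lower bound is only $n/d$.
This raises the question whether every $d$-regular digraph has a cycle factor with $O(n/d)$ cycles.
We answer it in the affirmative, for all $n$ and $d$, and with an efficient algorithm.

\subsection{Related Work}

Vishnoi~\cite{Vis} used estimates for permanents to obtain cycle factors with $O(n/\sqrt{\log d})$ cycles in regular graphs.
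The entropy bound $O((n\log d)/d)$ of Christoph et al.~\cite{CDG1}, which comes with a randomized algorithm, is the best previous bound for general~$d$; see Gajjala~\cite{Gaj} for more on the random cycle factor.
For $d=\Omega(n)$ and large $n$, the sharp bound $n/(d+1)$ is due to Gruslys and Letzter~\cite{GL} for graphs and to Lo, Patel, and Y{\i}ld{\i}z~\cite{LPY} for loopless digraphs.

Closest to our result is a second paper of Christoph et al.~\cite{CDG2}.
Using rotations, they partition every undirected $d$-regular graph into at most $2n/(d+1)$ \emph{paths}, and they deduce that connected $d$-regular graphs have tours of length $(1+O(1/d))n$.
This is optimal and improves on the bound $(1+O(1/\sqrt d))n$ of Feige, Ravi, and Singh~\cite{FRS}.
In the September 2026 version of~\cite{CDG1}, they point out three limits of that method: it gives no efficient algorithm, it does not work for digraphs, and it does not give cycle factors.
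Our result has none of these limits.
Note that a partition into few paths does not readily yield a cycle factor with few cycles, because the augmenting paths that complete it may create many new cycles.

Our method loosely resembles Algorithm~2 of Boehmer et al.~\cite{BBN}.
It grows an assignment greedily, exploits that only few choices would close a short cycle, and repairs a dead end by exchanging one review for two.
In the setting above, it avoids all cycles of length at most $z$ if the minimum in-degree and the minimum out-degree add up to at least $n+2z$.
In sparse digraphs such a local exchange need not exist.
We keep a \emph{fractional} assignment and spread each exchange over many alternating paths.
We borrow ideas from iterated rounding~\cite{BF,Ban}, from Gurvits' row-by-row induction on the optimum of a convex program~\cite{Gur}, and from Foster's theorem on effective resistances~\cite{Fos}.

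\subsection{Outline and Contributions}

We proceed in three steps.
First, in Section~\ref{sec:limits}, we observe that regular digraphs can force short cycles.
Hence one can hope to bound the number of cycles, but not the length of each cycle.

Second, in Section~\ref{sec:step}, we prove our main technical statement (Proposition~\ref{pr:step}): a well-spread fractional cycle factor stays well spread when we commit to a suitable arc and forbid the one arc that would close the resulting path into a cycle.

Third, in Section~\ref{sec:main}, we iterate this step.
For an absolute constant $T$, we obtain the following results.
\begin{enumerate}
\item A deterministic polynomial-time greedy algorithm finds a cycle factor with at most $Tn/d$ cycles in every $d$-regular digraph (Theorem~\ref{th:main}).
\item There is a random cycle factor that contains every arc with probability exactly $1/d$ and has at most $Tn/d$ cycles in expectation (Theorem~\ref{th:marginals}).
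\item Tours of length $(1+2T/d)n$ in connected regular graphs, and $2$-factors with $O(n/d)$ cycles in regular graphs of even degree, can be found in deterministic polynomial time (Corollary~\ref{co:undirected}).
\end{enumerate}
The constant $T$ is large, and we make no attempt to optimize it.

\section{Preliminaries}\label{sec:prelim}

Digraphs may have loops and opposite arcs, but no parallel arcs.
A digraph is \emph{$d$-regular} if all in- and out-degrees equal~$d\ge1$.
Loops and pairs of opposite arcs count as cycles.
Every vertex $v$ has two \emph{ends}, a tail end $v^+$ and a head end $v^-$.
We view an arc $g=(u,v)$ as the edge $\{u^+,v^-\}$ of a simple bipartite graph on the ends, and write $g\ni p$ if $p$ is an end of~$g$.
For a function $\phi$ on the ends, let $\nabla_g\phi:=\phi(u^+)-\phi(v^-)$.

A \emph{fractional cycle factor} assigns \emph{weights} $x_g\ge0$ to the arcs such that $\sum_{g\ni p}x_g=1$ for every end~$p$.
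It is \emph{$d$-spread} if all weights are at most $1/d$; this implies that there are at least $d$ vertices.
A $d$-regular digraph has the $d$-spread fractional cycle factor $x\equiv1/d$.
By the Birkhoff--von Neumann theorem, every fractional cycle factor is a convex combination of cycle factors.
A \emph{circulation} is a real vector $\Delta$ on the arcs with $\sum_{g\ni p}\Delta_g=0$ for every end~$p$.
We study the following problem (see Table~\ref{tab:notation} for the notation used later).

\begin{center}\begin{minipage}{0.9\linewidth}
\textsc{Few-Cycle Factor}\\
\textbf{Input:} A positive integer $d$ and an $n$-vertex digraph that has a $d$-spread fractional cycle factor.\\
\textbf{Task:} Find a cycle factor with $O(n/d)$ cycles.
\end{minipage}\end{center}

Let $e=(u,v)$ be an arc of a digraph $D$ with $u\ne v$, and let $\bar e:=(v,u)$.
Let $F(e)$ consist of all arcs leaving $u$, all arcs entering $v$, and the arc $\bar e$ if it is present.
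We obtain $D/e$ by deleting $F(e)$ and identifying $u$ with~$v$.
This \emph{contraction} creates no parallel arcs and, as $\bar e$ is deleted, no new loops.
Adding $e$ to a cycle factor of $D/e$ gives a cycle factor of $D$ with the same number of cycles.
Thus, it suffices to contract arcs until $O(n/d)$ vertices remain, while making sure that a cycle factor still exists.

\begin{table}[t]
\caption{Frequently used symbols}\label{tab:notation}
\begin{tabularx}{\linewidth}{lX}
\toprule
Symbol & Meaning\\
\midrule
$K$, $m$, $t$ & target order of the number of cycles, current number of vertices, and $t=m/K$\\
$\eta$, $\eps$, $\theta$, $\sigma$ & $\eta=t^{-1/50}$, $\eps=\eta^5$, $\theta=\eta^{15}$, and $\sigma=(1+\eta)/t$\\
$F(e)$ & arcs that disappear when $e$ is contracted\\
$f_g$, $\Phi_m$ & cost function of arc $g$ and total cost\\
$c_g$, $c(p)$ & conductance of arc $g$ and total conductance at end $p$\\
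$\En(\phi)$ & energy $\sum_g c_g(\nabla_g\phi)^2$\\
\bottomrule
\end{tabularx}
\end{table}

\section{Limits of What Can Be Guaranteed}\label{sec:limits}

A disjoint union of complete looped digraphs on $d$ vertices needs $n/d$ cycles, so our bound is optimal up to the constant.
One might hope for the stronger statement that all cycles can be made long.
A variant of an example with loops from~\cite{CDG1} rules this out.

\begin{proposition}
For every $d\ge2$, there is a loopless $d$-regular digraph in which every cycle factor contains a cycle of length two.
\end{proposition}
\begin{proof}
\emph{Construction.}
Take sets $U$ and $U'$ of $d$ and $d-1$ vertices, with all arcs between them in both directions.
For each $u\in U$, add a complete loopless digraph on $d+2$ new vertices, one of which is called~$u^*$.
Delete from it the arcs of two cycles that cover it and share only~$u^*$, and add the arcs $(u,u^*)$ and $(u^*,u)$.
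The result is $d$-regular.

\emph{Correctness.}
As $|U|>|U'|$, every cycle factor uses some arc $(u,u^*)$.
The only way back to $u$ is the arc $(u^*,u)$, so these two arcs form a cycle of the factor.
\end{proof}

\section{Contracting a Single Arc}\label{sec:step}

Fix a real $K\ge1$ and consider digraphs with $m$ vertices.
We set
\[
t:=m/K,\qquad \eta:=t^{-1/50},\qquad \eps:=\eta^5,\qquad \theta:=\eta^{15},\qquad \sigma:=(1+\eta)/t .
\]
Throughout this section, $t$ is at least a sufficiently large absolute constant $T_0$.
The constants hidden in $O(\cdot)$ are absolute and do not depend on~$T_0$.

Let $H$ be the Huber function: $H(r)=0$ for $r\le0$, $H(r)=r^2/2$ for $0\le r\le1$, and $H(r)=r-1/2$ for $r\ge1$.
We define
\[
A(y):=\sigma H(y/\sigma-1),\qquad B(y):=\theta H(y/\theta-\eps).
\]
The cost function of an arc $g$ is $f_g(y):=y$ if $g$ is a loop, and $f_g:=\eps A+B$ otherwise.
The \emph{cost} of a fractional cycle factor $x$ is $\Phi_m(x):=\sum_g f_g(x_g)$.
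It is convex and continuously differentiable.
Intuitively, $A$ charges a small price for exceeding the ideal weight $1/t$, while $B$ charges the full price for weights far above it.
The goal of this section is the following statement.

\begin{proposition}\label{pr:step}
There are absolute constants $L$ and $T_0$ with the following property.
Let $K\ge1$, let $m\ge T_0K$, and let $x$ be a fractional cycle factor of an $m$-vertex digraph $D$ with $\Phi_m(x)\le4K$.
Then there are a non-loop arc $e$ and a circulation $\Delta$ such that
\begin{enumerate}
\item[(a)] $\Delta$ vanishes outside the support of $x$ and outside the weakly connected component of $D$ containing~$e$,
\item[(b)] $x+\Delta$ is a fractional cycle factor with weight $1$ on $e$ and weight $0$ on $F(e)\setminus\{e\}$, and
\item[(c)] the restriction $x'$ of $x+\Delta$ to $D/e$ satisfies
\[
\Phi_{m-1}(x')\le\Phi_m(x)+\sum_g f_g'(x_g)\Delta_g+L\,\frac{\eta K}{m}.
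\]
\end{enumerate}
\end{proposition}

We will apply this to an optimal $x$, for which the linear term in~(c) vanishes.
The factor $\eta$ is essential: without it, the errors would add up to $K\log d$.
For the rest of the section, we fix $D$ and $x$ as in the proposition and discard all arcs of weight zero.
If $\bar e$ is absent, then terms referring to it are zero.

\subsection{Consequences of Small Cost}

For a function $k$, write $Qk(y):=yk'(y)-k(y)$, and let $q_g:=Qf_g(x_g)$.
Then $q_g=0$ for loops.
The following facts hold for $y>0$, with second derivatives taken where they exist:
\begin{align}
&0\le A',B'\le1,\qquad QA,QB\ge0,\qquad A''(y)\le2/y,\qquad B''(y)\le\min\{1/\theta,2/y\},\label{eq:der}\\
&y\le2A(y)\ \text{ if }y\ge3\sigma,\qquad y\le2B(y)\ \text{ if }y\ge2\theta,\qquad yB'(y)\le4B(y)\ \text{ if }y\ge2\eps\theta.\label{eq:low}
\end{align}
Here, \eqref{eq:der} is immediate from the definitions, and \eqref{eq:low} follows from $H(r)\ge r-1/2$ and $rH'(r)\le2H(r)$.
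We have $QA(y)\le y$.
Moreover, $QB(y)\le yB'(y)\le\eps y$ for $y\le2\eps\theta$, and $QB(y)\le3B(y)$ otherwise.
Hence,
\begin{equation}\label{eq:q}
0\le q_g\le3f_g(x_g)+2\eps x_g\qquad\text{and}\qquad\sum_gq_g\le12K+2\eps m=O(\eta m).
\end{equation}

We call an arc \emph{heavy} if it is a loop or has weight at least $\eta\theta$, and \emph{light} otherwise.
Let $h(p)$ be the total weight of the heavy arcs at an end~$p$.
We call an end \emph{protected} if it lies on a non-loop arc of weight greater than~$\eps\theta$.

\begin{lemma}\label{le:structure}
We have $\sum_gx_g^2=O(K)$ and $\sum_ph(p)=O(K/\eta)$.
There are $O(Kt^{1/2})$ protected ends.
\end{lemma}
\begin{proof}
The loops have total weight at most $4K$.
By \eqref{eq:low}, the non-loop arcs of weight at least $2\theta$ have total weight at most $8K$, and those of weight at least $3\sigma$ have total weight at most $8K/\eps$.
As the total weight is $m$, we get $\sum_gx_g^2\le4K+8K+2\theta\cdot8K/\eps+3\sigma m=O(K)$.

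A heavy non-loop arc has $B'(x_g)\ge\eta-\eps\ge\eta/2$, so \eqref{eq:low} gives $x_g\le8B(x_g)/\eta$.
This proves the second bound.
Finally, $\eps\theta=t^{-2/5}\ge3\sigma$, so at most $8K/(\eps^2\theta)=8Kt^{1/2}$ non-loop arcs have weight greater than~$\eps\theta$.
\end{proof}

\subsection{Admissible Arcs}

We now identify the arcs whose contraction is cheap to repair.
To this end, we turn the bipartite graph on the ends into an electrical network.
An arc $g$ gets conductance $c_g:=x_g$ if it is light and $c_g:=\eta x_g$ if it is heavy; this keeps the repairs away from heavy arcs.
Let $c(p):=\sum_{g\ni p}c_g\in[\eta,1]$, and for a function $\phi$ on the ends let
\[
\En(\phi):=\sum_gc_g(\nabla_g\phi)^2,\qquad P\phi(p):=\frac1{c(p)}\sum_{g=\{p,p'\}}c_g\,\phi(p').
\]
Further, let $S:=\sum_p\sum_{g\ni p}(c_g/c(p))^2$.
The next lemma is a smoothed form of Foster's theorem.

\begin{lemma}\label{le:foster}
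We have $S=O(K)$.
There are numbers $R_g\ge0$ with $\sum_gc_gR_g\le S$ such that, for all $\phi$ and~$g$,
\[
(\nabla_gP\phi)^2\le R_g\,\En(\phi)\qquad\text{and}\qquad\sum_pc(p)\big(\phi(p)-P\phi(p)\big)^2\le2\En(\phi).
\]
\end{lemma}
\begin{proof}
An end $p$ with $c(p)\ge1/2$ contributes at most $4\sum_{g\ni p}x_g^2$ to~$S$.
Every other end has $h(p)>1/2$, so there are $O(K/\eta)$ of them.
At such an end, $c_g/c(p)\le x_g$ for heavy arcs and $c_g/c(p)\le\theta$ for light arcs.
The ratios at $p$ add up to one, so $p$ contributes at most $\theta+\sum_{g\ni p}x_g^2$.
By Lemma~\ref{le:structure}, $S=O(K+K\theta/\eta)=O(K)$.

The operator $P$ is self-adjoint for the inner product with weights $c(p)$, and $\En$ is the quadratic form of $I-P$.
Let $\phi_i$ be an orthonormal eigenbasis, with eigenvalues $\lambda_i\in[-1,1]$.
Then $\En(\phi_i)=1-\lambda_i$; in particular, $\nabla_g\phi_i=0$ for all $g$ if $\lambda_i=1$.
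Set
\[
R_g:=\sum_{i:\lambda_i<1}\frac{\lambda_i^2(\nabla_g\phi_i)^2}{1-\lambda_i}.
\]
For $\phi=\sum_i\xi_i\phi_i$ we have $\En(\phi)=\sum_i(1-\lambda_i)\xi_i^2$.
The first inequality now follows from Cauchy--Schwarz, and the second from $(1-\lambda_i)^2\le2(1-\lambda_i)$.
Lastly,
\[
\sum_gc_gR_g=\sum_{i:\lambda_i<1}\lambda_i^2\le\operatorname{tr}P^2=\sum_{g=\{p,p'\}}\frac{2c_g^2}{c(p)c(p')}\le S.\qedhere
\]
\end{proof}

We call an end $p$ \emph{weak} if $\sum_{g\ni p}c_gR_g>\eta^2$, or if $p$ lies on an arc $g=\{p,p'\}$ with $c_g>\eta^2\min\{c(p),c(p')\}$.
An arc $e=(u,v)$ is \emph{admissible} if $u\neq v$, $R_e\le\eta^2$, and none of $u^+$, $v^-$, and $v^+$ is weak.

\begin{lemma}\label{le:admissible}
The inadmissible arcs have total weight $O(K/\eta^4)$.
Every admissible arc has weight at most~$\eta$.
\end{lemma}
\begin{proof}
There are at most $2S/\eta^2+2S/\eta^4$ weak ends, and each makes arcs of total weight at most two inadmissible.
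Since $x_g\le c_g/\eta$, the arcs with $R_g>\eta^2$ have total weight at most $S/\eta^3$.
The loops have total weight at most $4K$.
If $e=(u,v)$ is admissible, then $x_e\le c_e/\eta\le\eta\,c(u^+)\le\eta$.
\end{proof}

\subsection{The Fractional Exchange}

When $F(e)$ is deleted, the neighboring ends lose weight, which has to be restored on the remaining arcs.
An electrical flow would do this with small energy, but it might make some weights negative.
The following lemma provides small energy and small congestion at once.
It applies to any finite network with oriented edges and positive conductances, and $\langle\cdot,\cdot\rangle$ denotes the standard inner product.

\begin{lemma}\label{le:flow}
Let $\alpha$ and $\beta$ be non-negative vectors on the nodes of a network with energy $\En'$, let $\nu:=\alpha+\beta$, and let $W\ge0$.
Suppose that, for every function $\phi$ on the nodes,
\[
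\text{(i)}\quad\langle\alpha-\beta,\phi\rangle^2\le W\En'(\phi),\qquad\qquad
\text{(ii)}\quad\min_{r\in\mathbb R}\sum_p\nu(p)(\phi(p)-r)^2\le\frac{\En'(\phi)}{128}.
\]
Then there is a vector $\Delta$ on the edges with $|\Delta_g|\le c_g/4$ for all $g$, with $\sum_g\Delta_g^2/c_g\le8W$, and with $\sum_g\Delta_g\nabla_g\phi=\langle\alpha-\beta,\phi\rangle$ for all~$\phi$.
\end{lemma}
\begin{proof}
Let $J(\phi):=\sum_gc_g\min\{(\nabla_g\phi)^2,|\nabla_g\phi|\}$.
We first show that
\begin{equation}\label{eq:dual}
\langle\alpha-\beta,\phi\rangle\le J(\phi)/8+8W\qquad\text{for all }\phi.
\end{equation}
By (i), adding a constant to $\phi$ changes neither side.
So we may assume that each of the sets $\{\phi>0\}$ and $\{\phi<0\}$ carries at most half of the mass of~$\nu$.
Let $\phi_0$ be $\phi$ truncated to $[-1,1]$.
Then $|\nabla_g\phi_0|\le\min\{|\nabla_g\phi|,2\}$, so $\En'(\phi_0)\le2J(\phi)$, and (i) gives
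\[
\langle\alpha-\beta,\phi_0\rangle\le\sqrt{2WJ(\phi)}\le J(\phi)/16+8W .
\]
Next, let $\psi:=\sqrt{1+\phi_+}-1$, where $r_+:=\max\{r,0\}$.
Since $|\sqrt{1+r}-\sqrt{1+r'}|^2\le\min\{|r-r'|^2,|r-r'|\}$ for $r,r'\ge0$, we have $\En'(\psi)\le J(\phi)$.
As $\psi$ vanishes on at least half of the mass of $\nu$, Cauchy--Schwarz gives $\langle\nu,\psi\rangle^2\le\frac12\langle\nu,1\rangle\langle\nu,\psi^2\rangle$.
Thus, $\langle\nu,\psi^2\rangle\le2\min_r\langle\nu,(\psi-r)^2\rangle\le J(\phi)/64$ by~(ii).
Moreover, $(\phi-1)_+=(\psi^2+2\psi-1)_+\le2\psi^2$, so $\langle\nu,(\phi-1)_+\rangle\le J(\phi)/32$.
The same holds for $-\phi$.
Hence $\langle\alpha-\beta,\phi-\phi_0\rangle\le\langle\nu,|\phi-\phi_0|\rangle\le J(\phi)/16$, and \eqref{eq:dual} follows.

Now consider
\[
\Lambda(\Delta,\phi):=\sum_g\Delta_g^2/c_g+\langle\alpha-\beta,\phi\rangle-\sum_g\Delta_g\nabla_g\phi
\]
for $\Delta$ in the box $|\Delta_g|\le c_g/4$.
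The function $\Lambda$ is continuous, convex in $\Delta$, and affine in $\phi$, and the box is compact.
By the minimax theorem~\cite{Sio}, $\min_\Delta\sup_\phi\Lambda=\sup_\phi\min_\Delta\Lambda$.
Given $\phi$, let $\Delta_g$ be $c_g/4$ times the truncation of $\nabla_g\phi$ to $[-1,1]$.
Then $\Lambda(\Delta,\phi)\le\langle\alpha-\beta,\phi\rangle-\frac3{16}J(\phi)\le8W$ by~\eqref{eq:dual}.
So some $\Delta$ in the box has $\sup_\phi\Lambda(\Delta,\phi)\le8W$.
The supremum is finite only if the part of $\Lambda$ that is linear in $\phi$ vanishes, so this $\Delta$ is as required.
\end{proof}

With this tool, we can repair the contraction of every admissible arc.

\begin{lemma}\label{le:exchange}
For every admissible arc $e$ there is a circulation $\Delta^e$ that satisfies (a) and (b) of Proposition~\ref{pr:step} and has $|\Delta^e_g|\le c_g/2$ for all $g\notin F(e)$.
These circulations can be chosen such that $W_e:=\sum_{g\notin F(e)}(\Delta^e_g)^2/c_g$ satisfies
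\[
\sum_{e\text{ admissible}}x_eW_e=O(K).
\]
\end{lemma}
\begin{proof}
Let $e=(u,v)$, $a:=u^+$, and $b:=v^-$.
Delete $a$, $b$, and $F(e)$ from the network, and let $\En'$ be the energy of what remains.
We extend each function $\phi$ on the remaining ends to $a$ and $b$ such that $\phi(a)=P\phi(a)$ and $\phi(b)=P\phi(b)$.
This is possible because the two equations have determinant $1-c_e^2/(c(a)c(b))\ge1-\eta^4$.

\emph{The deleted arcs carry little energy.}
Let $\chi:=\phi-P\phi$, so $\chi(a)=\chi(b)=0$.
For an arc $g=\{a,p\}$ we have $|\nabla_g\phi|\le|\nabla_gP\phi|+|\chi(p)|$ and, as $a$ is not weak, $c_g\le\eta^2c(p)$.
By Lemma~\ref{le:foster},
\begin{equation}\label{eq:star}
\sum_{g\ni a}c_g(\nabla_g\phi)^2\le2\sum_{g\ni a}c_gR_g\,\En(\phi)+2\eta^2\sum_pc(p)\chi(p)^2\le6\eta^2\En(\phi).
\end{equation}
The same bound holds at~$b$.
Since $v^+$ is not weak, we similarly get
\begin{equation}\label{eq:reverse}
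c_{\bar e}(\nabla_{\bar e}\phi)^2\le3c_{\bar e}\big(R_{\bar e}\,\En(\phi)+\chi(v^+)^2+\chi(u^-)^2\big)\le9\eta^2\En(\phi).
\end{equation}
Thus, $\En'(\phi)\ge(1-21\eta^2)\En(\phi)\ge\En(\phi)/2$.
Note also that $(\nabla_e\phi)^2=(\nabla_eP\phi)^2\le R_e\En(\phi)$.

\emph{Replacing the arcs at $a$ and $b$.}
For a tail end $p\ne a$, let $\alpha(p)$ be the weight of the arc $\{p,b\}$.
For a head end $p\ne b$, let $\beta(p)$ be the weight of the arc $\{a,p\}$.
All other entries of $\alpha$ and $\beta$ are zero.
The weights at each end add up to one, so
\[
\langle\alpha-\beta,\phi\rangle=\sum_{g\ni a}x_g\nabla_g\phi+\sum_{g\ni b}x_g\nabla_g\phi-(1+x_e)\nabla_e\phi .
\]
We have $\sum_{g\ni a}c_g\nabla_g\phi=c(a)\chi(a)=0$.
Hence we may replace $x_g$ by $x_g-c_g$ in the first sum, and then only heavy arcs contribute.
By Cauchy--Schwarz and \eqref{eq:star}, the square of this sum is at most $(h(a)/\eta)\cdot6\eta^2\En(\phi)$.
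The second sum is bounded in the same way.
So condition (i) of Lemma~\ref{le:flow} holds with $W=O(R_e+\eta h(a)+\eta h(b))$.
For condition~(ii), take $r=\phi(a)$.
Using $x_g\le c_g/\eta$, \eqref{eq:star}, and $R_e\le\eta^2$, we get
\[
\sum_p\nu(p)(\phi(p)-r)^2\le\sum_{g\ni a}x_g(\nabla_g\phi)^2+2\sum_{g\ni b}x_g(\nabla_g\phi)^2+2(\nabla_e\phi)^2\le20\eta\,\En(\phi)\le\frac{\En'(\phi)}{128}.
\]

\emph{Replacing the arc $\bar e$.}
Now let $\alpha$ and $\beta$ put mass $x_{\bar e}$ on $v^+$ and on $u^-$, respectively.
By \eqref{eq:reverse}, $x_{\bar e}(\nabla_{\bar e}\phi)^2\le18\eta\,\En'(\phi)$.
This gives (ii), and it gives (i) with $W=18\eta x_{\bar e}$.

\emph{The circulation.}
Outside $F(e)$, let $\Delta^e$ be the sum of the two vectors provided by Lemma~\ref{le:flow}.
Taking $\phi$ to be the indicator of a remaining end $p$, we see that this sum adds at $p$ exactly the weight that $F(e)$ had at~$p$.
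Outside the weakly connected component of $e$ no weight has to be restored, so we may reset $\Delta^e$ to zero there.
Setting $\Delta^e_e:=1-x_e$ and $\Delta^e_g:=-x_g$ for the other arcs of $F(e)$ yields a circulation.
It satisfies (a) and (b), since $|\Delta^e_g|\le c_g/2\le x_g/2$ outside $F(e)$.
Furthermore,
\[
W_e=O\big(R_e+\eta h(a)+\eta h(b)+\eta x_{\bar e}\big).
\]
We multiply by $x_e$ and sum over the admissible arcs.
The terms $x_eR_e$ add up to at most $S$ over the light arcs and to at most $\eta^2\sum_ph(p)$ over the heavy arcs.
The other terms add up to at most $\eta\sum_ph(p)+\eta\sum_gx_g^2$.
By Lemmas~\ref{le:structure} and~\ref{le:foster}, the total is $O(K)$.
\end{proof}

\subsection{Choosing the Arc}

After a contraction, the cost is measured with the parameters for $m-1$ vertices, which we mark with a hat.
Let $\lambda:=\hat\sigma/\sigma-1$, $\lambda':=\hat\theta/\theta-1$, and $\mu:=\hat\eps/\eps-1$.
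All three are positive and $O(1/m)$.
From $1+\rho/m\le(m/(m-1))^\rho\le1+\rho/(m-1)$ for $\rho\in[0,1]$, we get
\begin{equation}\label{eq:rates}
\lambda\ge\frac{1+\eta/100}{m},\qquad\lambda'\ge\frac{3}{10m},\qquad\mu\le\frac1{8m}.
\end{equation}
The first-order saving caused by this change of parameters is $s_g:=0$ for a loop and
\[
s_g:=\lambda\eps\,QA(x_g)+\lambda'\,QB(x_g)-\mu\eps A(x_g)
\]
for every other arc.
Note that $s_g\le O(1/m)\,q_g$.

\begin{lemma}\label{le:taylor}
For every arc $g$ and every real $\xi$ with $|\xi|\le c_g/2$,
\[
\hat f_g(x_g+\xi)\le f_g(x_g)+f_g'(x_g)\,\xi-s_g+O(\eta)\,\frac{\xi^2+x_g^2/m^2}{c_g}.
\]
\end{lemma}
\begin{proof}
This is clear for loops, so let $g$ be a non-loop arc and $y:=x_g$.
For $k\in\{A,B\}$, let $M_k$ be the supremum of $k''$ on $[y/4,3y/2]$.
For $\rho\in[0,1]$, Taylor's theorem at $y$ gives
\begin{equation}\label{eq:taylor}
(1+\rho)\,k\Big(\frac{y+\xi}{1+\rho}\Big)\le k(y)+k'(y)\xi-\rho\,Qk(y)+M_k(\xi^2+\rho^2y^2).
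\end{equation}
For $k=A$ and $\rho=\lambda$, the left-hand side equals $\hat A(y+\xi)$.
For $k=B$ and $\rho=\lambda'$, it is at least $\hat B(y+\xi)$, because $\hat\eps\ge\eps$.
By \eqref{eq:der}, $\eps M_A\le8\eps/y\le8\eta/c_g$.
If $g$ is heavy, then $M_B\le8/y=8\eta/c_g$, and if $g$ is light, then $M_B\le1/\theta\le\eta/c_g$.

We have $\hat f_g=\eps\hat A+\hat B+\mu\eps\hat A$, and \eqref{eq:taylor} handles the first two terms.
For the third, $\hat A\le A$ and $A'\le1$ give
\[
\mu\eps\hat A(y+\xi)\le\mu\eps A(y)+\mu\eps|\xi|\le\mu\eps A(y)+\eps(\xi^2+\mu^2y^2)/y .
\]
As $\eps/y\le\eta/c_g$, adding the three bounds proves the lemma.
\end{proof}

It remains to average over the admissible arcs.
We choose arcs at protected ends less often, so that large weights grow more slowly than the threshold $\theta$.
We still choose them at a positive rate, so that excess weight is used up faster than its price $\eps$ rises.

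\begin{proof}[Proof of Proposition~\ref{pr:step}]
For an admissible arc $e$, let $x^e$ be the restriction of $x+\Delta^e$ to $D/e$, and let
\[
\Gamma_e:=\Phi_{m-1}(x^e)-\Phi_m(x)-\sum_gf_g'(x_g)\Delta^e_g .
\]
We need an admissible $e$ with $\Gamma_e\le O(\eta K/m)$.
Apply Lemma~\ref{le:taylor} to all arcs outside $F(e)$.
By Lemma~\ref{le:structure}, $\sum_gx_g^2/c_g\le m+O(K/\eta^2)=O(m)$.
Inserting the values of $\Delta^e$ on $F(e)$ and using $s_g\le O(1/m)q_g$ there, we obtain
\begin{equation}\label{eq:gamma}
\Gamma_e\le\big(1+O(1/m)\big)\sum_{g\in F(e)}q_g-f_e'(x_e)-\sum_gs_g+O(\eta W_e+\eta/m).
\end{equation}

\emph{The averaging weights.}
Let $\omega(p):=1/8$ if the end $p$ is protected, and $\omega(p):=1$ otherwise.
For an arc $g=\{p,p'\}$, let $\bar\omega_g:=\omega(p)+\omega(p')$.
Let $\omega_g:=\min\{\omega(p),\omega(p')\}$ if $g$ is admissible, and $\omega_g:=0$ otherwise.
By Lemmas~\ref{le:structure} and~\ref{le:admissible}, the sum $Z:=\sum_ex_e\omega_e$ satisfies $(1-O(t^{-1/2}))m\le Z\le m$.
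Since $t^{-1/2}=\eta^{25}$, it follows from \eqref{eq:rates} that
\begin{equation}\label{eq:Z}
Z\lambda\ge1,\qquad Z\lambda'\ge1/4,\qquad Z\mu\le1/8 .
\end{equation}

\emph{Summing \eqref{eq:gamma}.}
If $g\in F(e)$, then $e$ shares an end with $g$ or $g=\bar e$.
As $\sum_{e\ni p}x_e\omega_e\le\omega(p)$ for every end $p$, we get
\[
\sum_ex_e\omega_e\sum_{g\in F(e)}q_g\le\sum_g\bar\omega_gq_g+\sum_{e\text{ admissible}}x_eq_{\bar e}.
\]
By \eqref{eq:q} and Lemma~\ref{le:admissible}, the last sum is at most $3\eta\,\Phi_m(x)+2\eps\sum_gx_g^2=O(\eta K)$.
By \eqref{eq:q} again, the whole right-hand side is $O(\eta m)$, so the factor $1+O(1/m)$ in \eqref{eq:gamma} adds only $O(\eta)$.
Using $x_ef_e'(x_e)=q_e+f_e(x_e)$, Lemma~\ref{le:exchange}, and $K\ge1$, we arrive at
\[
\sum_{e\text{ admissible}}x_e\omega_e\Gamma_e\le\sum_g\Big((\bar\omega_g-\omega_g)q_g-\omega_gf_g(x_g)-Zs_g\Big)+O(\eta K).
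\]

\emph{Bounding the summands.}
The summand of a loop is zero.
The summand of any other arc $g$ is $\eps X_g+Y_g$, where
\begin{align*}
X_g&:=(\bar\omega_g-\omega_g-Z\lambda)\,QA(x_g)-(\omega_g-Z\mu)\,A(x_g),\\
Y_g&:=(\bar\omega_g-\omega_g-Z\lambda')\,QB(x_g)-\omega_gB(x_g).
\end{align*}
If $x_g\le\eps\theta$, then $Y_g=0$.
Otherwise both ends of $g$ are protected, so $\bar\omega_g=1/4$ and $Y_g\le0$ by~\eqref{eq:Z}.
If $g$ is admissible, then $\bar\omega_g-\omega_g\le1$ and $\omega_g\ge1/8$, so $X_g\le0$ by~\eqref{eq:Z}.
If $g$ is inadmissible, then $X_g\le QA(x_g)+A(x_g)=x_gA'(x_g)\le x_g$.
By Lemma~\ref{le:admissible}, the summands therefore add up to at most $O(\eps K/\eta^4)=O(\eta K)$.

Hence $\sum_ex_e\omega_e\Gamma_e\le O(\eta K)$.
Since $Z\ge m/2$, some admissible arc $e$ has $\Gamma_e\le O(\eta K/m)$.
\end{proof}

\section{Cycle Factors with Few Cycles}\label{sec:main}

We now fix an integer $T\ge T_0$ with $50L(T-1)^{-1/50}\le1$.
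Then, for all $K\ge1$, the error terms of Proposition~\ref{pr:step} satisfy
\begin{equation}\label{eq:sum}
\sum_{m>TK}L\,(m/K)^{-1/50}\,\frac Km\le LK^{51/50}\int_{(T-1)K}^\infty r^{-51/50}\,dr\le K .
\end{equation}

\subsection{A Greedy Algorithm}

For an $m$-vertex digraph $D$, let $\opt(D)$ be the minimum of $\Phi_m$ over its fractional cycle factors, with $\opt(D)=\infty$ if there is none.
Algorithm~\ref{alg:greedy} repeatedly commits to the arc that keeps this value smallest.

\begin{algorithm}[t]
\caption{Greedy contraction for \textsc{Few-Cycle Factor}.}\label{alg:greedy}
$K\gets n/d$; $M\gets\emptyset$\;
\While{$D$ has more than $TK$ vertices}{
  for each non-loop arc $e$, estimate $\opt(D/e)$ up to an additive error of $1/(2n)$\;
  choose an arc $e$ with the smallest estimate\;
  $M\gets M\cup\{e\}$; $D\gets D/e$\;
}
\Return the union of $M$ and an arbitrary cycle factor of $D$\;
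\end{algorithm}

\begin{theorem}\label{th:main}
If an $n$-vertex digraph has a $d$-spread fractional cycle factor, in particular if it is $d$-regular, then it has a cycle factor with at most $Tn/d$ cycles.
Algorithm~\ref{alg:greedy} finds one in deterministic polynomial time.
\end{theorem}
\begin{proof}
If $d\le T$, then every cycle factor will do, so let $d>T$.
Initially, $t=d$, and a $d$-spread fractional cycle factor has all weights at most $1/t\le\sigma\le\eps\theta$.
Only its loops have positive cost, so $\opt(D)\le n/d=K$.

Consider an iteration that starts with $m$ vertices and $\opt(D)\le3K$.
Let $x$ be optimal, and take $e$ and $\Delta$ from Proposition~\ref{pr:step}.
By~(a), $x+r\Delta$ is a fractional cycle factor for all reals $r$ close to zero.
Thus, optimality gives $\sum_gf_g'(x_g)\Delta_g=0$, and (c) yields $\opt(D/e)\le\opt(D)+L\eta K/m$.
The arc chosen by the algorithm is worse by at most $1/n$.
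By \eqref{eq:sum} and induction, $\opt(D)\le K+K+1\le3K$ throughout.
In particular, the final digraph has a cycle factor.
This factor has at most $TK$ cycles, and adding $M$ does not change their number.

It remains to bound the running time.
Each $f_g$ is convex with slopes in $[0,2]$.
On $[0,1]$, it can therefore be approximated within $1/(2n^3)$ by the maximum of polynomially many affine functions with rational coefficients of polynomial size, and these can be computed in polynomial time.
There are at most $n^2$ arcs, so each estimate takes one linear program of polynomial size.
The last step is a bipartite matching problem.
\end{proof}

In the reviewing setting of the introduction, this means that for every regular qualification graph we can compute an assignment in which, for all $z$ simultaneously, at most a fraction $Tz/d$ of the agents lie on review cycles of length at most~$z$.

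\subsection{Prescribed Arc Probabilities}

Randomized assignments with controlled probabilities are another defense against manipulation in reviewing~\cite{Jec}.
The uniform distribution on cycle factors gives no such control: even in a regular digraph, it may use an arc with probability close to one (see \cite{ACFK} and the discussion in~\cite{CDG1}).
We show that the probabilities can be prescribed exactly without losing our bound.

\begin{theorem}\label{th:marginals}
Let $x$ be a $d$-spread fractional cycle factor of an $n$-vertex digraph $D$.
Then there is a random cycle factor of $D$ that contains each arc $g$ with probability $x_g$ and has at most $Tn/d$ cycles in expectation.
\end{theorem}
\begin{proof}
Again, we may assume that $d>T$.
Take $N$ disjoint copies of $D$ and set $K:=Nn/d\ge N$.
We contract arcs until at most $TK$ vertices remain.
For a fractional cycle factor $x'$ of the current $m$-vertex digraph and an arc $g$ of $D$, let $y_g(x')$ be the total weight of the $N$ copies of~$g$.
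Here, contracted arcs count as $1$ and all other deleted arcs count as~$0$.
Let
\[
\Psi_m(x'):=\Phi_m(x')+\|y(x')-Nx\|_2^2/n^3 .
\]
Initially, $\min\Psi_m\le K$, as witnessed by using $x$ on every copy.

Suppose that $\min\Psi_m\le3K$ and $m>TK$.
We apply Proposition~\ref{pr:step} to a minimizer $x'$ and contract the resulting arc.
By~(a), the circulation $\Delta$ lives in a single copy of $D$, so we can regard it as a vector on the arcs of~$D$.
By~(b), the vector $y$ changes by exactly~$\Delta$.
The entries of $\Delta$ lie in $[-1,1]$, so $\|\Delta\|_2^2\le n^2$.
Hence, by~(c), the minimum of $\Psi$ increases by at most
\[
\Big(\sum_gf_g'(x'_g)\Delta_g+\frac{2\langle y(x')-Nx,\Delta\rangle}{n^3}\Big)+\frac1n+L\,\frac{\eta K}m .
\]
The term in parentheses is the derivative of $\Psi_m$ at $x'$ in direction $\Delta$, which is zero by optimality and~(a).
There are at most $Nn$ contractions, so \eqref{eq:sum} shows that $\min\Psi_m\le K+N+K\le3K$ throughout.

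At the end, write a minimizer $x'$ as the mean of a random cycle factor of the final digraph.
Add the contracted arcs and restrict the result to a uniformly random copy of~$D$.
This random cycle factor of $D$ has at most $TK/N=Tn/d$ cycles in expectation.
Its vector of arc probabilities is $y(x')/N$, and $\|y(x')/N-x\|_2^2\le3Kn^3/N^2\le3n^4/N$.
The distributions on the cycle factors of $D$ form a compact set, so a limit point for $N\to\infty$ proves the theorem.
\end{proof}

\subsection{Undirected Graphs and Tours}

A \emph{tour} is a closed walk that visits every vertex.
The first and third reduction below follow Vishnoi~\cite{Vis} and Lo et al.~\cite{LPY}, respectively.

\begin{corollary}\label{co:undirected}
Let $G$ be a simple $d$-regular graph on $n$ vertices with $d\ge2$.
Each of the following objects exists and can be found in deterministic polynomial time:
\begin{enumerate}
\item a tour of length at most $(1+2T/d)n$, if $G$ is connected;
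\item a $2$-factor with at most $2Tn/d$ cycles, if $d$ is even;
\item a $2$-factor with at most $Tn/d$ cycles that contains a given perfect matching, if $G$ is bipartite.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first part, replace each edge by two opposite arcs and apply Theorem~\ref{th:main}.
Connect the resulting $k\le Tn/d$ cycles by $k-1$ edges of $G$, each taken twice.
This gives a connected spanning multigraph with even degrees and $n+2(k-1)$ edges, and we output an Euler tour of it.

For the second part, orient each component of $G$ along an Euler tour.
The resulting digraph is $(d/2)$-regular and has no cycles of length one or two, so Theorem~\ref{th:main} gives the claim.

For the third part, let the matching be $\{u_iv_i\}_{i}$, with all $u_i$ on the same side.
Draw an arc from $i$ to $j\ne i$ whenever $u_iv_j$ is an edge.
This loopless digraph is $(d-1)$-regular and has $n/2$ vertices.
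Theorem~\ref{th:main} gives a cycle factor with at most $Tn/(2d-2)\le Tn/d$ cycles.
Its arcs, together with the matching, form a $2$-factor of $G$ with the same number of cycles.
\end{proof}

\section{Conclusion}

We determined the number of cycles needed in a cycle factor of a regular digraph up to a constant factor.
Although single short cycles can be forced, a greedy choice of arcs, combined with fractional exchanges, always gets by with $O(n/d)$ cycles.

Several questions remain.
Our method stops at a large constant value of $t$ and thus says nothing about the best constant.
In particular, we do not know whether the bound $n/(d+1)$ for dense loopless digraphs~\cite{LPY} holds for all~$d$.
It would also be interesting to know whether every cycle factor in the distribution of Theorem~\ref{th:marginals} can have $O(n/d)$ cycles.
Finally, our algorithm solves many linear programs, and a faster combinatorial algorithm would be desirable.

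\begin{thebibliography}{99}
\bibitem{ACFK} M.~Ab\'ert, P.~Csikv\'ari, P.~E. Frenkel, and G.~Kun. Matchings in Benjamini--Schramm convergent graph sequences. \emph{Trans. Amer. Math. Soc.}, 368(6):4197--4218, 2016.
\bibitem{Ban} N.~Bansal. On a generalization of iterated and randomized rounding. In \emph{Proc. STOC}, 2019.
\bibitem{BF} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Appl. Math.}, 3(1):1--8, 1981.
\bibitem{BBN} N.~Boehmer, R.~Bredereck, and A.~Nichterlein. Combating collusion rings is hard but possible. In \emph{Proc. AAAI}, 2022. Preprint on arXiv, December 2021.
\bibitem{CDG1} M.~Christoph, N.~Dragani\'c, A.~Gir\~ao, E.~Hurley, L.~Michel, and A.~M\"uyesser. Cycle-factors of regular graphs via entropy. In \emph{Proc. FOCS}, 2025. Extended version: arXiv:2507.19417, September 2026.
\bibitem{CDG2} M.~Christoph, N.~Dragani\'c, A.~Gir\~ao, E.~Hurley, L.~Michel, and A.~M\"uyesser. New bounds for linear arboricity and related problems. \emph{J. Eur. Math. Soc.}, to appear. arXiv:2507.20500.
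\bibitem{FRS} U.~Feige, R.~Ravi, and M.~Singh. Short tours through large linear forests. In \emph{Proc. IPCO}, pages 273--284, 2014.
\bibitem{Fos} R.~M. Foster. The average impedance of an electrical network. In \emph{Reissner Anniversary Volume}, pages 333--340, 1949.
\bibitem{Gaj} R.~Gajjala. Counterexamples to an extremal conjecture for random cycle-factors. arXiv:2604.26101, 2026.
\bibitem{GL} V.~Gruslys and S.~Letzter. Cycle partitions of regular graphs. \emph{Combin. Probab. Comput.}, 30(4):526--549, 2021.
\bibitem{Gur} L.~Gurvits. Van der Waerden/Schrijver--Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all. \emph{Electron. J. Combin.}, 15:R66, 2008.
\bibitem{Jec} S.~Jecmen, H.~Zhang, R.~Liu, N.~B. Shah, V.~Conitzer, and F.~Fang. Mitigating manipulation in peer review via randomized reviewer assignments. In \emph{Proc. NeurIPS}, 2020.
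\bibitem{LPY} A.~Lo, V.~Patel, and M.~A. Y{\i}ld{\i}z. Cycle partitions in dense regular digraphs and oriented graphs. \emph{Forum Math. Sigma}, 13:e79, 2025.
\bibitem{Sio} M.~Sion. On general minimax theorems. \emph{Pacific J. Math.}, 8(1):171--176, 1958.
\bibitem{Vis} N.~K. Vishnoi. A permanent approach to the traveling salesman problem. In \emph{Proc. FOCS}, pages 76--80, 2012.
\end{thebibliography}

\end{document}
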